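\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sy}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vect}{\operatorname{vec}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Lower Bounds for All Semidefinite Regularizers\\ in Sparse and Low-Rank Sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a tractable convex regularizer can recover a sparse, low-rank matrix from a number of measurements close to its degrees of freedom. For regularizers expressible by semidefinite programs the answer is no, and no complexity assumption is needed. Every regularizer with a semidefinite representation of size $r$ needs $m\gtrsim\min\{n,Rs^2/\log^{5/2}(rn)\}$ Gaussian measurements to approximate $n\times n$ matrices that are sums of $R$ products of $s$-sparse vectors. This follows from a general theorem. In Gaussian models, a low-degree moment bound implies a lower bound against every semidefinite relaxation of subexponential size, at an arbitrarily small loss in signal strength. We also obtain the quadratic barrier for sparse phase retrieval, the barrier $n^{p/2}$ for tensors of order $p$, and the optimality of the spectral bound for the Sherrington--Kirkpatrick Hamiltonian among all relaxations of size $\exp(o(n^{2/5}))$.
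\end{abstract}

\section{Introduction}

This paper is about the number $m$ of linear measurements $y=\A(X_\star)+\eta\in\R^m$ that a convex program needs in order to recover a matrix $X_\star\in\R^{n\times n}$ that is both sparse and of low rank. The basic example is $X_\star=uv^\top$ with $s$-sparse $u$ and $v$, which arises when sparse phase retrieval or blind deconvolution is written as a linear problem. About $s\log n$ Gaussian measurements determine such a matrix stably. The $\ell_1$-norm needs about $s^2\log n$ of them, and the nuclear norm about $n$.

\subsection{Related work I}

Oymak et al.\ \cite{oymak} proved that combining these two norms still requires $m\gtrsim\min\{s^2,n\}$. Related results hold for sparse phase retrieval \cite{livor}, for tensors \cite{mu}, and for optimally weighted combinations \cite{kliesch}. They concern regularizers assembled from given norms and leave open whether a new regularizer does better. Convexity itself is no obstacle. The atomic norm \cite{crpw} of the sparse rank-$1$ matrices has near-optimal statistical performance, but it is hard to compute \cite{rov}. Semidefinite relaxations of atomic norms were proposed in \cite{crpw,cj} as a way to trade measurements for running time.

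These negative results motivated non-convex methods, among them Sparse Power Factorization \cite{lwb} and the elastic-net functional of Maly \cite{maly}, which is our starting point. Maly treats non-orthogonal sparse decompositions and bounds the error of global minimizers. Efficient methods with near-optimal $m$ are known for signals with dominant entries \cite{lwb} and for nested measurements \cite{bahmani,fgjr}. For general signals and measurements the known guarantees remain suboptimal, see the recent survey \cite{survey}. Evidence for a barrier in closely related problems comes from the planted clique conjecture \cite{berthet,brennan} and from low-degree polynomials \cite{arpino}.

\subsection{Problem setting}\label{sec:setting}

We identify matrices and tensors with vectors in $\R^N$ and observe
\begin{equation}\label{eq:model}
y=\A(X_\star)+\eta,\qquad \A(Z)=m^{-1/2}\big(\ip{A_i,Z}\big)_{i\in[m]} .
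\end{equation}
The operator $\A$ is \emph{Gaussian} if the $A_i$ are independent standard Gaussian vectors. We study the programs
\begin{equation}\label{eq:program}
\min_Z\ \Psi\big(y-\A(Z)\big)+\alpha f(Z),
\end{equation}
where $\alpha>0$ and $\Psi\colon\R^m\to[0,\infty]$ is any loss with $\Psi(0)=0$. This covers penalized and constrained formulations. The regularizer $f\colon\R^N\to\R\cup\{\infty\}$ is convex and lower semicontinuous. It may be designed with full knowledge of the signal class, but it does not depend on $\A$ or $y$.

\begin{definition}[Size]
A set $K\subset\R^N$ has \emph{size at most $r$} if it is the image, under an affine map, of the intersection of an affine subspace with the cone of positive semidefinite $r\times r$ matrices. A regularizer has size at most $r$ if all its sublevel sets do.
\end{definition}

Nothing is assumed about symmetry, about the coefficients, or about the time needed to find the representation. Sizes add under intersection, and a Euclidean ball has size at most $N+1$. The $\ell_1$-norm, the group $\ell_{1,2}$-norm, the nuclear norm, and their sums, maxima and infimal convolutions have polynomial size. Level $k$ of the sum-of-squares hierarchy has size $N^{O(k)}$.

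A \emph{signal distribution} is a finitely supported probability measure $\pi$ on the unit sphere of $\R^N$. The following parameter comes from the low-degree method \cite{kwb}.

\begin{definition}[Low-degree threshold]
For independent $X,X'\sim\pi$ and an integer $D\ge2$, let
\[
m_D(\pi)=\min_{1\le k\le D}\left(\frac{k!}{\E|\ip{X,X'}|^k}\right)^{1/k}.
\]
\end{definition}

Our main example is as follows. Let $\mathcal U_{s,b}\subset\R^{sb}$ consist of the vectors that have exactly one non-zero entry, equal to $\pm s^{-1/2}$, in each of $s$ consecutive blocks of length $b$. For $Rs^2\le n^2$ put $q=\lfloor\sqrt R\rfloor$ and $b=\lfloor n/(qs)\rfloor$. We denote by $\pi_{n,s,R}$ the law of the block matrix
\begin{equation}\label{eq:prior}
X=q^{-1}\big(u_{ij}v_{ij}^\top\big)_{i,j\in[q]},\qquad u_{ij},v_{ij}\ \text{independent and uniform in }\mathcal U_{s,b},
\end{equation}
padded with zeros to size $n\times n$. It has unit norm and is a sum of at most $R$ products of $s$-sparse vectors. Hence it belongs to the sets $S_s^R$ and $K_s^R$ of \cite{maly}. There are at most $(2n)^{2Rs}$ such matrices, so by the Johnson--Lindenstrauss lemma exhaustive search recovers them robustly from $O(Rs\log n)$ Gaussian measurements.

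\subsection{Contribution}

We prove three things.
\begin{enumerate}
\item A matrix-valued function on Gaussian space that is non-negative when tested against polynomials of low degree is, after slight smoothing, exponentially close to being positive semidefinite pointwise (Theorem \ref{thm:pos}). As a consequence, the pseudo-calibration recipe of \cite{bhkkmp} yields feasible points of \emph{every} semidefinite relaxation of subexponential size (Theorem \ref{thm:cal}).
\item For every signal distribution $\pi$, every regularizer of size $r$ needs $m\gtrsim m_D(\pi)$ Gaussian measurements, where $D\simeq\log^{5/2}(rN)$ (Theorem \ref{thm:rec}). For sparse low-rank matrices this reads
\[
m\gtrsim\min\Big\{n,\ \frac{Rs^2}{\log^{5/2}(rn)}\Big\}.
\]
For $R=1$, the bound of Oymak et al.\ thus holds, up to logarithms, for all regularizers of polynomial size.
\item The quadratic barrier persists for robust recovery if the data misfit is relaxed as well, and for rank-$1$ measurements (Theorem \ref{thm:lift}). When $s$ is somewhat larger than $\sqrt n$, sparsity does not even improve the leading constant of the Gaussian width (Theorem \ref{thm:sharp}).
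\end{enumerate}
All results are unconditional. They do not apply to non-convex algorithms or to relaxations whose feasible set depends on the data in other ways than those described here.

\subsection{Related work II}

Lee, Raghavendra and Steurer \cite{lrs} proved superpolynomial size bounds for general semidefinite relaxations of combinatorial problems. Their objectives are worst-case and live on a small set of coordinates, so their bounds do not control Gaussian widths. Brown-Cohen and Raghavendra \cite{bcr} proved average-case bounds for \emph{linear} relaxations of random constraint satisfaction problems.

Average-case bounds for the sum-of-squares hierarchy are known for planted clique \cite{bhkkmp}, for sparse and tensor PCA \cite{hkprss,pr}, and for the Sherrington--Kirkpatrick Hamiltonian \cite{gjjpr}. These works construct a candidate solution by pseudo-calibration and then prove its positivity by a long analysis adapted to the problem. It has been conjectured that low-degree bounds alone imply such lower bounds \cite{hkprss,rss}. Theorem \ref{thm:cal} proves a Gaussian form of this conjecture, cf.\ Remark \ref{rem:conj}. To our knowledge, neither this implication nor the resulting bounds for general semidefinite relaxations were known.

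As in \cite{lrs}, we approximate a positive semidefinite function by squares of polynomials. The new step is Lemma \ref{lem:half}: smoothing the function and subtracting one smooth square leaves a positive semidefinite remainder with at most half the squared norm. Iterating this gives exponential accuracy.

\subsection{Outline and Notation}

Section \ref{sec:main} contains the results and the shorter proofs. The other proofs are in Section \ref{sec:proofs}, and Section \ref{sec:disc} lists open questions.

The letters $c,C$ denote positive absolute constants that may change from line to line, and $\lesssim$, $\gtrsim$, $\simeq$ hide such constants. We write $\Sy^r$ for the symmetric $r\times r$ matrices, $M_-\succeq0$ for the negative part of $M\in\Sy^r$, and $B^N$ for the Euclidean unit ball. The vectors $g,g'$ are independent and standard Gaussian. The support function of $K$ is $h_K(x)=\sup_{z\in K}\ip{x,z}$, and $w(K)=\E h_K(g)$ is the Gaussian width. For matrix-valued functions on $\R^N$ we set
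\[
\ip{F,H}_{L_2}=\E\tr F(g)^*H(g),\qquad \|F\|_{L_2}^2=\E\|F(g)\|_F^2,\qquad \|F\|_{L_4}^4=\E\tr\big(F(g)^*F(g)\big)^2 .
\]
H\"older's inequality gives $\|FH\|_{L_2}\le\|F\|_{L_4}\|H\|_{L_4}$. The Ornstein--Uhlenbeck semigroup
\[
T_tF(x)=\E F\big(e^{-t}x+\sqrt{1-e^{-2t}}\,g\big)
\]
is self-adjoint, contracts both norms, and multiplies the Hermite component of degree $k$ by $e^{-kt}$. The orthonormal Hermite polynomials are denoted by $H_k$. For Gaussian concentration, nets, Bernstein's inequality and singular values of Gaussian matrices we refer to \cite{versh}.

\section{Main Results}\label{sec:main}

Section \ref{sec:general} constructs feasible points of an arbitrary relaxation. Section \ref{sec:rec} turns them into lower bounds for reconstruction, which Section \ref{sec:examples} evaluates for matrices and tensors. Sections \ref{sec:lift} and \ref{sec:sharp} give two further applications.

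\subsection{General Properties of Semidefinite Relaxations}\label{sec:general}

Everything rests on the following inequality, which is proved in Section \ref{sec:proofpos}. Its constants depend on neither $N$ nor $r$.

\begin{theorem}[Positivity after smoothing]\label{thm:pos}
Let $d\ge1$ and $\eps\in(0,1]$. Let $W\colon\R^N\to\Sy^r$ be square integrable, and assume that
\begin{equation}\label{eq:lowpos}
\E\big[v(g)^\top W(g)v(g)\big]\ge0
\end{equation}
for all polynomial maps $v\colon\R^N\to\R^r$ of degree at most $d$. Then
\[
\|(T_\eps W)_-\|_{L_2}\le C\exp\big(-c\,\eps^{3/5}d^{2/5}\big)\,\|W\|_{L_2}.
\]
\end{theorem}

A \emph{planted model} is a random pair $(X,Y)$, where $X$ takes finitely many values and $Y\in\R^N$ has finite moments. Fix $D\ge2$. For each value $x$ of $X$, let $L_x$ be the unique polynomial of degree at most $D$ with
\begin{equation}\label{eq:L}
\ip{L_x,\varphi}_{L_2}=\E[\varphi(Y)\mid X=x]\quad\text{for all polynomials $\varphi$ of degree at most $D$.}
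\end{equation}
By self-adjointness, $T_\eps L_x$ satisfies \eqref{eq:L} with $Y$ replaced by $Y_\eps=e^{-\eps}Y+\sqrt{1-e^{-2\eps}}\,g'$, where $g'$ is independent of $(X,Y)$. With an independent copy $X'$ of $X$, define
\[
\Lambda^2=\E\big|\ip{L_X,L_{X'}}_{L_2}\big|,\qquad \ell=\E_X[T_\eps L_X].
\]
Then $\E\ell(g)=1$ and $1\le\|\ell\|_{L_2}\le\Lambda$. The next theorem says that a small relaxation, given pure noise $g$, contains a point that behaves like the planted signal.

\begin{theorem}[Pseudo-calibration for arbitrary relaxations]\label{thm:cal}
Let $\eps\in(0,1]$. Let $K$ be a set of size at most $r$ in any finite-dimensional space, and let $Z_x\in K$ for each value $x$ of $X$. Then there are a convex combination $\bar Z$ of the $Z_x$, a function $\delta\colon\R^N\to(0,\infty)$ with $\ell+\delta>0$ and
\begin{equation}\label{eq:delta}
\|\delta\|_{L_2}\le Cr\Lambda\exp\big(-c\,\eps^{3/5}D^{2/5}\big),
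\end{equation}
and a continuous map $\hat Z\colon\R^N\to K$ with values in the affine hull of the $Z_x$, such that
\begin{equation}\label{eq:cal}
\E\big[(\ell+\delta)(g)\,F(g,\hat Z(g))\big]=\E F(Y_\eps,Z_X)+\E\big[\delta(g)F(g,\bar Z)\big]
\end{equation}
whenever $F(g,z)$ is affine in $z$ and a polynomial of degree at most $D$ in $g$.
\end{theorem}

\begin{proof}
Choose a positive semidefinite preimage of each $Z_x$ in the representation of $K$, and append a $1\times1$ diagonal block equal to $1$. Restrict the resulting matrices to the sum of their ranges, which has dimension $r'\le r+1$, and call them $Q_x$. For real coefficients $c_x$ of any sign,
\begin{equation}\label{eq:affine}
\sum_xc_xQ_x\succ0\quad\Longrightarrow\quad \sum_xc_x>0\quad\text{and}\quad\frac{\sum_xc_xZ_x}{\sum_xc_x}\in K .
\end{equation}
The first conclusion is read off the appended block. The second holds because the corresponding affine combination of the preimages is positive semidefinite and stays in the affine subspace.

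We next rescale, in the spirit of \cite{bdp}. Let $\bar Q=\sum_x\bar c_xQ_x$ maximize the determinant over all convex combinations. Then $\bar Q\succ0$, and differentiating $\log\det$ in the direction $Q_x-\bar Q$ gives $\tr(\bar Q^{-1}Q_x)\le r'$. Replacing $Q_x$ by $\bar Q^{-1/2}Q_x\bar Q^{-1/2}$ preserves \eqref{eq:affine}. We may therefore assume that $\bar Q=I$ and $\|Q_x\|_F\le\tr Q_x\le r+1$.

Let $W=\E_X[L_XQ_X]$. Then
\[
\|W\|_{L_2}^2=\E\big[\ip{L_X,L_{X'}}_{L_2}\tr(Q_XQ_{X'})\big]\le(r+1)^2\Lambda^2 .
\]
If $v$ has degree at most $\lfloor D/2\rfloor$, then \eqref{eq:L} shows that the left-hand side of \eqref{eq:lowpos} equals $\E[v(Y)^\top Q_Xv(Y)]\ge0$. By Theorem \ref{thm:pos}, the function $\delta(g)=\|(T_\eps W(g))_-\|_F+e^{-D}$ satisfies \eqref{eq:delta}. Put
\[
c_x(g)=\Pr[X=x]\,T_\eps L_x(g)+\delta(g)\bar c_x .
\]
We have $\sum_xc_xQ_x=T_\eps W+\delta I\succ0$ and $\sum_xc_x=\ell+\delta$. By \eqref{eq:affine}, $\ell+\delta>0$ and $\hat Z=\sum_xc_xZ_x/(\ell+\delta)$ lies in $K$. Finally, $(\ell+\delta)F(g,\hat Z)=\sum_xc_xF(g,Z_x)$. Taking expectations gives \eqref{eq:cal} with $\bar Z=\sum_x\bar c_xZ_x$.
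\end{proof}

\begin{remark}\label{rem:conj}
If $K$ is a moment relaxation, then $\hat Z$ is the pseudo-calibrated solution of \cite{bhkkmp}, up to the correction $\delta$. Compared with the conjectures in \cite{hkprss,rss}, we require a Gaussian null model, a feasible set that does not depend on the instance, and a small amount of noise. Moreover, the usual low-degree norm is defined without the absolute value that appears in $\Lambda$. In return, no symmetry is needed and $K$ is arbitrary.
\end{remark}

All planted models in this paper are of the following form.

\begin{lemma}\label{lem:hermite}
Let $X$ be a random unit vector with finitely many values, and let $Y=(Y_1,\dots,Y_m)$ with $Y_i=\xi_iX+(I-XX^\top)g_i$. Here the $g_i$ are standard Gaussian vectors, the $\xi_i$ are scalars with finite moments, and $X$, the $g_i$ and the $\xi_i$ are independent. Then
\[
\ip{L_x,L_{x'}}_{L_2}=\sum_{\kappa\in\mathbb N_0^m,\ |\kappa|\le D}\ \ip{x,x'}^{|\kappa|}\prod_{i=1}^m\big(\E H_{\kappa_i}(\xi_i)\big)^2 .
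\]
\end{lemma}

\begin{proof}
Expand $L_x$ in the Hermite basis of an orthonormal coordinate system whose first vector is $x$. The other coordinates of $Y_i$ are standard Gaussian, so $L_x=\sum_{|\kappa|\le D}\prod_i\E[H_{\kappa_i}(\xi_i)]\,H_{\kappa_i}(\ip{g_i,x})$. Now use $\E[H_j(\ip{g,x})H_k(\ip{g,x'})]=\mathbf 1_{j=k}\ip{x,x'}^k$.
\end{proof}

\subsection{Reconstruction Properties of Minimizers}\label{sec:rec}

A set of small size has large Gaussian width as soon as it correlates with a fraction of the signals.

\begin{theorem}[Gaussian width]\label{thm:width}
Let $\pi$ be a signal distribution and let $\eps,\beta,\rho\in(0,1]$. Let $K\subset2B^N$ be a compact set of size at most $r$ with $\pi\{x:h_K(x)\ge\rho\}\ge\beta$. If $D\ge C\eps^{-3/2}\log^{5/2}(2r/(\beta\eps))$, then
\[
w(K)\ge e^{-3\eps}\rho\sqrt{m_D(\pi)}-\frac{7}{\beta\sqrt\eps}.
\]
\end{theorem}

\begin{proof}
Draw $X$ from $\pi$ conditioned on $h_K(X)\ge\rho$, and choose $Z_x\in K$ with $\ip{x,Z_x}\ge\rho$. Let $Y=\lambda X+g$ with $\lambda=e^{-\eps}\sqrt{m_D(\pi)}$. This is the model of Lemma \ref{lem:hermite} with a single $\xi\sim\mathcal N(\lambda,1)$, for which $\E H_k(\xi)=\lambda^k/\sqrt{k!}$. Removing the conditioning from both copies of $X$ gives
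\[
\Lambda^2\le\beta^{-2}\sum_{k=0}^D\frac{\lambda^{2k}}{k!}\,\E_{\pi\otimes\pi}|\ip{X,X'}|^k\le\beta^{-2}\sum_{k\ge0}e^{-2\eps k}\le\frac{2}{\beta^2\eps}.
\]
By the assumption on $D$, Theorem \ref{thm:cal} holds with $\|\delta\|_{L_2}\le\eps$. Apply \eqref{eq:cal} to $F(g,z)=\ip{g,z}$. The right-hand side is at least $e^{-\eps}\lambda\rho-2\eps$. Since $h_K$ is $2$-Lipschitz, the Gaussian Poincar\'e inequality gives $\operatorname{Var}h_K(g)\le4$. As $\ell+\delta>0$ and $w(K)\ge0$, the left-hand side is at most
\[
\E\big[(\ell+\delta)(g)\,h_K(g)\big]\le(1+\eps)\,w(K)+2(\Lambda+\eps).
\]
Comparing the two bounds proves the claim.
\end{proof}

We can now state the main result on reconstruction.

\begin{theorem}[Failure of all small regularizers]\label{thm:rec}
Let $\pi$ be a signal distribution and let $f$ be a regularizer of size at most $r$. Assume that
\[
D\ge C\log^{5/2}(2rN)\qquad\text{and}\qquad m\le c\,m_D(\pi).
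\]
Let $\A$ be Gaussian and let $X_\star\sim\pi$ be independent of $\A$. With probability at least $1-C\,m_D(\pi)^{-1/2}$ the following holds. For every $y=\A(X_\star)+\eta$ with $\|\eta\|_2\le1$ there is a point $Z'$ with
\[
\A(Z')=y,\qquad \|Z'-X_\star\|_2\ge0.9,\qquad f(Z')\le\min_{\|Z-X_\star\|_2\le1/2}f(Z).
\]
In particular, for all $\Psi$ and $\alpha$, and even for $\eta=0$, either no minimizer of \eqref{eq:program} lies within distance $1/2$ of $X_\star$, or $Z'$ is a minimizer as well.
\end{theorem}

\begin{proof}
Write $m_D=m_D(\pi)$ and $\Sigma=\E[X_\star X_\star^\top]$, where $X_\star$ is viewed as a vector. Since $\tr\Sigma=1$,
\begin{equation}\label{eq:cov}
N^{-1/2}\le\|\Sigma\|_F=\big(\E\ip{X,X'}^2\big)^{1/2}\le\sqrt2/m_D .
\end{equation}
Let $\beta=700/\sqrt{m_D}$. We may assume $\beta\le1$, as the claim is otherwise void. By \eqref{eq:cov}, $1/\beta\le N$.

Put $\tilde f(x)=\min\{f(Z):\|Z-x\|_2\le1/2\}$, and let $t\in\R\cup\{\infty\}$ be minimal with $\pi\{\tilde f\le t\}\ge\beta$. Then $\tilde f(X_\star)\ge t$ with probability at least $1-\beta$. The set $K=\{f\le t\}\cap2B^N$ is compact and convex, and its size is at most $r+N+1$. If $x$ is a unit vector with $\tilde f(x)\le t$, then $h_K(x)\ge1/2$. Theorem \ref{thm:width} with $\eps=1$ and $\rho=1/2$ yields
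\[
w:=w(K)\ge\sqrt{m_D}/100 .
\]

We now use the Dvoretzky--Milman argument. The support function of $\sqrt m\,\A(K)$ is $\phi(v)=h_K(\sum_iv_iA_i)$. For each unit vector $v$, Gaussian concentration gives $\Pr[|\phi(v)-w|>w/4]\le2e^{-w^2/128}$. Take a union bound over a $\frac18$-net of the sphere with at most $17^m$ points. Outside an event of probability $2e^{-cm_D}$, subadditivity then gives $\phi\le\frac87\cdot\frac54w=\frac{10}7w$ on the sphere, and consequently $\phi\ge\frac34w-\frac18\cdot\frac{10}7w\ge\frac w2$. Hence
\[
\A(K)\supset\frac{w}{2\sqrt m}\,B^m .
\]
Outside a further event of probability $e^{-cm_D}$ we have $\|\A(X_\star)\|_2+1\le w/(100\sqrt m)$. For every admissible $y$ there is then a point $Z_1\in K$ with $\A(Z_1)=50y$.

Let $Z_0$ be the point of least norm in $K\cap\ker\A$, and $Z_0=0$ if this set is empty. It depends only on $\A$. By \eqref{eq:cov}, $\E\ip{X_\star,Z_0}^2\le4\sqrt2/m_D$, so $|\ip{X_\star,Z_0}|\le1/20$ with probability at least $1-C/m_D$. On the intersection of all these events, $Z'=\frac{49}{50}Z_0+\frac1{50}Z_1$ lies in $K$ and satisfies $\A(Z')=y$. Moreover, $f(Z')\le t\le\tilde f(X_\star)$ and
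\[
\|Z'-X_\star\|_2\ge1-\ip{X_\star,Z'}\ge1-\tfrac1{20}-\tfrac2{50}\ge0.9 .\qedhere
\]
\end{proof}

\begin{remark}
If $f$ is a norm, the first alternative holds. Indeed, then $0<t<\infty$, and $Z_1/50$ fits the data exactly with $f(Z_1/50)<t$.
\end{remark}

\subsection{Simultaneously Structured Signals}\label{sec:examples}

It remains to compute moments. The following lemma is proved in Section \ref{sec:proofmoment}.

\begin{lemma}\label{lem:moment}
For $Rs^2\le n^2$ one has $m_D(\pi_{n,s,R})\gtrsim\min\{n,Rs^2/(D+\log R)\}$. For $R=1$, the same bound holds if $uv^\top$ in \eqref{eq:prior} is replaced by $uu^\top$.
\end{lemma}

\begin{corollary}[Sparse low-rank matrices]\label{cor:matrix}
Let $n\ge2$ and $Rs^2\le n^2$. Let $f$ be a regularizer of size at most $r$ on $\R^{n\times n}$, and put
\[
m_*=\min\Big\{n,\ \frac{Rs^2}{\log^{5/2}(rn)}\Big\}.
\]
If $m\le c\,m_*$ and $X_\star\sim\pi_{n,s,R}$, then the conclusion of Theorem \ref{thm:rec} holds with probability at least $1-Cm_*^{-1/2}$.
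\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:rec} and Lemma \ref{lem:moment} with $D\simeq\log^{5/2}(rn)\gtrsim\log R$.
\end{proof}

\begin{remark}
These signals are recovered by the $\ell_1$-norm from $O(Rs^2\log n)$ measurements and by the nuclear norm from $O(Rn)$ measurements \cite{crpw}. For polynomial $r$, the corollary is therefore sharp up to logarithms if $Rs^2\le n$, and for every $s$ if $R$ is bounded. For $R=1$, $s\le\sqrt n$ and large $s$, any regularizer that succeeds with $m\le s^{2-\gamma}$ measurements must satisfy $rn\ge\exp(c\,s^{2\gamma/5})$.
\end{remark}

\begin{corollary}[Tensors]
Let $p\ge3$, and let $X_\star=u_1\otimes\dots\otimes u_p$ with independent $u_j$ uniform in $\{\pm n^{-1/2}\}^n$. The conclusion of Theorem \ref{thm:rec} holds for every regularizer of size at most $r$ if
\[
m\le c_p\,n^{p/2}\big/\log^{5(p-2)/4}(2rn),
\]
where $c_p>0$ depends only on $p$.
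\end{corollary}

\begin{proof}
Khintchine's inequality gives $\E|\ip{X,X'}|^k\le(k/n)^{pk/2}$. Since $k!\ge(k/e)^k$, we get $m_D\ge e^{-1}n^{p/2}D^{1-p/2}$. Take $D\simeq\log^{5/2}(2rn^p)$.
\end{proof}

Rank-$1$ tensors have only $O(pn)$ degrees of freedom. For even $p$, the rate $n^{p/2}$ is attained by the nuclear norm of the square unfolding \cite{mu}.

\subsection{Relaxed Misfits and Rank-1 Measurements}\label{sec:lift}

A relaxation can be made stronger than \eqref{eq:program} by lifting the least-squares misfit too. Write $M(X)=(1,\vect X)(1,\vect X)^\top\in\Sy^{n^2+1}$, and let $B$ be the matrix with $B(1,\vect X)=\A(X)-y$. The \emph{relaxed misfit} $F(M)=\tr(BMB^\top)$ is linear in $M$ and satisfies $F(M(X))=\|y-\A(X)\|_2^2$. The sum-of-squares hierarchy for least squares, for instance, minimizes $F$ over a set containing all admissible $M(X)$. We consider two settings.
\begin{itemize}
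\item[(a)] $\A$ is Gaussian, and $\mathcal X$ consists of all $uv^\top$ with $s$-sparse unit vectors $u,v$.
\item[(b)] $A_i=a_ia_i^\top$ with independent standard Gaussian $a_i\in\R^n$, and $\mathcal X$ consists of all $uu^\top$ with an $s$-sparse unit vector $u$. This is sparse phase retrieval.
\end{itemize}

\begin{theorem}\label{thm:lift}
Consider (a) or (b) with $s\le n/2$, and let $\tau\in(0,1]$. Let $\mathcal K\subset\Sy^{n^2+1}$ have size at most $r$ and contain $M(X)$ for all $X\in\mathcal X$. Assume that
\[
m+D\le c\min\{n,s^2/D\},\qquad\text{where}\quad D=\big\lceil C\tau^{-3/2}\log^{5/2}(rn/\tau)\big\rceil .
\]
Fix any $X_\star\in\mathcal X$ and let $y=\A(X_\star)$. With probability at least $0.99$ there is an $M\in\mathcal K$, with first column $(1,\vect Z)$, such that
\[
\ip{Z,X_\star}=0\qquad\text{and}\qquad\|y-\A(Z)\|_2^2\le F(M)\le\tau .
\]
\end{theorem}

Thus, already at noise level $\sqrt\tau$, the relaxation accepts an estimate that is orthogonal to the signal. The proof is in Section \ref{sec:prooflift}. A constraint $Z\in K$ of small size is a special case: let $\mathcal K$ consist of the positive semidefinite matrices whose first column lies in $\{1\}\times K$.

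\subsection{A Sharp Constant}\label{sec:sharp}

Since $\eps$ in Theorem \ref{thm:cal} may be arbitrarily small, the method also gives exact constants. The set $\Delta_n=\{Z\in\Sy^n:Z\succeq0,\ \tr Z=1\}$ ignores sparsity altogether and has width $(1+o(1))\sqrt{2n}$.

\begin{theorem}\label{thm:sharp}
Let $n\to\infty$, let $s=s(n)$ divide $n$, and let $r=r(n)$ satisfy $\log^{5/2}(rn)=o(s^2/n)$. If $K\subset\Sy^n$ has size at most $r$ and contains $uu^\top$ for all $u\in\mathcal U_{s,n/s}$, then
\[
w(K)\ge(1-o(1))\sqrt{2n}.
\]
\end{theorem}

The proof is in Section \ref{sec:proofsharp}. For $s=n$, the vectors $u$ range over the normalized hypercube, and maximizing $\ip{g,uu^\top}$ is the Sherrington--Kirkpatrick problem. Hence no relaxation of the cut polytope of size $\exp(o(n^{2/5}))$ improves asymptotically on the largest eigenvalue. For the sum-of-squares hierarchy at levels up to a small power of $n$, this was proved in \cite{gjjpr}.

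\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:pos}}\label{sec:proofpos}

We need two lemmas. The first bounds the variance of a matrix square root.

\begin{lemma}\label{lem:half}
Let $A$ be a random positive semidefinite matrix with $\E\|A^2\|_F^2<\infty$. Then $V=\E A^2-(\E A)^2$ satisfies
\[
V\succeq0\qquad\text{and}\qquad\|V\|_F^2\le\tfrac12\,\E\|A^2\|_F^2 .
\]
\end{lemma}

\begin{proof}
We use a known variant of the Powers--St\o rmer inequality \cite{ando}: for $A,B\succeq0$,
\begin{equation}\label{eq:ps}
\|(A-B)^2\|_F\le\|A^2-B^2\|_F .
\end{equation}
To verify it, let $(e_i)$ be an orthonormal eigenbasis of $A-B$ with eigenvalues $\lambda_i$. From $2(A^2-B^2)=(A-B)(A+B)+(A+B)(A-B)$ we get $e_i^\top(A^2-B^2)e_i=\lambda_i\,e_i^\top(A+B)e_i$. Since $e_i^\top(A+B)e_i\ge|\lambda_i|$, summing the squares of these diagonal entries gives \eqref{eq:ps}.

Clearly $V=\E(A-\E A)^2\succeq0$. The Frobenius norm is monotone on the positive semidefinite cone, so $V\preceq\E A^2$ implies $\|V\|_F^2\le\|\E A^2\|_F^2$. Now let $B=(\E A^2)^{1/2}$. Then $V\preceq V+(\E A-B)^2=\E(A-B)^2$. Jensen's inequality and \eqref{eq:ps} give
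\[
\|V\|_F^2\le\E\|A^2-B^2\|_F^2=\E\|A^2\|_F^2-\|\E A^2\|_F^2 .
\]
Adding the two bounds on $\|V\|_F^2$ proves the lemma.
\end{proof}

The second lemma is a matrix-valued heat smoothing estimate. Estimates of this type, and their proof by complex analysis, can be found in \cite{mn,ei}. We include the argument.

\begin{lemma}\label{lem:approx}
Let $A\colon\R^N\to\R^{r\times r}$ satisfy $\|A\|_{L_4}<\infty$, and let $t\in(0,1]$. There is a real matrix polynomial $B$ of degree at most $d$ with
\[
\|T_tA-B\|_{L_4}\le\exp(-c\,d\,t^{3/2})\,\|A\|_{L_4}.
\]
\end{lemma}

\begin{proof}
The distance to the finite-dimensional space of polynomials of degree at most $d$ is attained and is continuous in $A$. By density and scaling we may thus assume that $A$ is a polynomial with $\|A\|_{L_4}=1$. Then $T_zA$ is defined for all $z\in\mathbb C$ by the Hermite expansion.

We first show that $\|T_zA\|_{L_4}\le1$ on the sector $S=\{|\arg z|\le\pi/3\}$. Let $z=\sigma e^{i\varphi}$, $F=T_zA$ and $F_j=\partial_jF$. Gaussian integration by parts gives
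\begin{align*}
\frac{d}{d\sigma}\|F\|_{L_4}^4&=-4\operatorname{Re}\Big(e^{i\varphi}\sum_j\E\tr\big(\partial_j(F^*FF^*)\,F_j\big)\Big)\\
&=-4\sum_j\E\operatorname{Re}\Big(e^{i\varphi}\Big[\|F^*F_j\|_F^2+\|F_jF^*\|_F^2+\tr(F^*F_jF^*F_j)\Big]\Big).
\end{align*}
The modulus of the last trace is bounded by each of the two squared norms, hence by half their sum. The derivative is therefore non-positive when $\cos\varphi\ge1/2$.

By the Hahn--Banach theorem there is a complex linear functional $\chi$ of norm at most $1$ that vanishes on the complex matrix polynomials of degree at most $d$, and for which $\chi(T_tA)$ is the $L_4$-distance of $T_tA$ to these polynomials. Put $\phi(z)=\chi(T_zA)$. Then $|\phi|\le1$ on $S$, and $\phi(z)=P(e^{-z})$ for a polynomial $P$ with a zero of order greater than $d$ at the origin. The segment $2+i[-\pi,\pi]$ lies in $S$, so $|P|\le1$ on the circle of radius $e^{-2}$. The Schwarz lemma yields $|\phi(z)|\le e^{-d}$ for $\operatorname{Re}z\ge3$.

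The map $\psi(z)=(8-z^{3/2})/(8+z^{3/2})$ sends the interior of $S$ conformally onto the unit disc, and $\psi(4)=0$. Fix an absolute constant $\rho\in(0,1)$ such that $|\psi(z)|\le\rho$ implies $\operatorname{Re}z\ge3$. Then $\rho<\psi(t)<1$, and Hadamard's three-circle theorem applied to $\phi\circ\psi^{-1}$ gives
\[
|\phi(t)|\le\exp\Big(-d\,\frac{\log(1/\psi(t))}{\log(1/\rho)}\Big).
\]
Since $\log(1/\psi(t))\ge t^{3/2}/4$, this is the required bound on the distance. Let $B$ be the real part of a best approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Put $a=\eps^{3/5}d^{2/5}$. The claim is trivial for $a<1$, so assume $a\ge1$. Let $k=\lceil a\rceil$ and $t=\eps/k$. Then $dt^{3/2}=a^{5/2}/k^{3/2}\ge a/3$.

Let $B$ be a real matrix polynomial of degree at most $d$. Applying \eqref{eq:lowpos} to its columns gives $\ip{W,BB^\top}_{L_2}\ge0$. By the definition of $T_\sigma$, the function $T_\sigma(BB^\top)$ is an average of functions of the same form. Hence
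\begin{equation}\label{eq:squares}
\ip{T_\sigma W,BB^\top}_{L_2}\ge0\qquad\text{for all }\sigma\ge0 .
\end{equation}

Define recursively
\[
P_0=(T_\eps W)_-,\qquad A_j=P_j^{1/2},\qquad P_{j+1}=T_tP_j-(T_tA_j)^2 .
\]
Apply Lemma \ref{lem:half} to the random matrix $A_j(e^{-t}x+\sqrt{1-e^{-2t}}\,g)$ and integrate over Gaussian $x$. This shows that $P_{j+1}\succeq0$, so the recursion is well defined, and that
\[
\|P_j\|_{L_2}\le2^{-j/2}\|P_0\|_{L_2}.
\]
Unrolling the recursion gives
\begin{equation}\label{eq:unroll}
T_\eps P_0=P_k+\sum_{j=0}^{k-1}T_{(k-1-j)t}\big[(T_tA_j)^2\big].
\end{equation}
By Lemma \ref{lem:approx} there are polynomials $B_j$ of degree at most $d$ with $\|T_tA_j-B_j\|_{L_4}\le e^{-ca}\|A_j\|_{L_4}$. In particular, $\|B_j\|_{L_4}\le2\|A_j\|_{L_4}$. Since $\|A_j\|_{L_4}^2=\|P_j\|_{L_2}$, H\"older's inequality yields
\[
\|(T_tA_j)^2-B_jB_j^\top\|_{L_2}\le3e^{-ca}\|P_j\|_{L_2}.
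\]
Pairing \eqref{eq:unroll} with $W$ and using \eqref{eq:squares}, we obtain
\[
-\|P_0\|_{L_2}^2=\ip{T_\eps W,P_0}_{L_2}=\ip{W,T_\eps P_0}_{L_2}\ge-\Big(2^{-k/2}+3e^{-ca}\sum_{j\ge0}2^{-j/2}\Big)\|W\|_{L_2}\|P_0\|_{L_2}.
\]
As $k\ge a$, the theorem follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:moment}}\label{sec:proofmoment}

In this proof, $\|\cdot\|_k$ applied to a scalar random variable is its $L_k$-norm. Put $n'=sb\ge n/(2q)$. For independent uniform $u,u'\in\mathcal U_{s,b}$, the overlap $\ip{u,u'}$ is a sum of $s$ independent symmetric variables bounded by $1/s$, and its variance is $1/n'$. By \eqref{eq:prior}, $\ip{X,X'}=q^{-2}\ip{\omega,\omega'}$, where $\omega,\omega'\in\R^{q^2}$ consist of independent copies of this overlap. Bernstein's inequality gives, for fixed $a\in\R^{q^2}$ and $k\ge1$,
\begin{equation}\label{eq:bern}
\|\ip{a,\omega}\|_k\lesssim\sqrt{k/n'}\,\|a\|_2+(k/s)\,\|a\|_\infty .
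\end{equation}
Let $k'=k+\log R$. By Khintchine's inequality and the symmetry of the $\omega_j$,
\[
\big\|\,\|\omega\|_2\big\|_k\lesssim\Big\|\sum_j\omega_j\Big\|_k\lesssim q\sqrt{k/n'}+k/s .
\]
Moreover, $\big\|\,\|\omega\|_\infty\big\|_k\le R^{1/k'}\|\omega_1\|_{k'}\lesssim\sqrt{k'/n'}+k'/s$. Using \eqref{eq:bern} with $a=\omega'$, we get
\[
\|\ip{X,X'}\|_k\lesssim\frac{k}{q^2}\Big(\frac q{n'}+\frac{\sqrt{k'}}{s\sqrt{n'}}+\frac{k'}{s^2}\Big)\lesssim k\Big(\frac1n+\frac{k'}{Rs^2}\Big),
\]
where we used $2\sqrt{k'}/(s\sqrt{n'})\le1/n'+k'/s^2$ and $q^2\ge R/4$. Since $(k!)^{1/k}\ge k/e$, the first claim follows. For $X=uu^\top$ we have $\|\ip{X,X'}\|_k=\|\omega_1\|_{2k}^2\lesssim k/n+k^2/s^2$, which gives the second. \qed

\subsection{Proof of Theorem \ref{thm:lift}}\label{sec:prooflift}

Intersect $\mathcal K$ with the positive semidefinite cone. This increases its size by at most $n^2+1$ and ensures $F\ge0$ on $\mathcal K$.

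In case (a) put $p=1$, $x=\vect X$ and $a_i=\vect A_i$. In case (b) put $p=2$ and $x=u$. In both cases $\ip{A_i,X}=\ip{a_i,x}^p$ and $\ip{X,X'}=\ip{x,x'}^p$. The numbers $t_i=\ip{a_i,x_\star}$ are independent and standard Gaussian, and $y_i=t_i^p/\sqrt m$.

Choose $n-s$ rows and $n-s$ columns on which $X_\star$ vanishes, with equal index sets in case (b). Draw $X$ on this submatrix from the corresponding rank-$1$ distribution of Lemma \ref{lem:moment}, so that $m_D\gtrsim\min\{n,s^2/D\}$. Let $g_i$ be the restriction of $a_i$ to the chosen coordinates. Then $g=(g_1,\dots,g_m)$ is standard Gaussian and independent of $t=(t_i)$. On the affine hull of the matrices $M(X)$, the relaxed misfit depends on the measurements only through $t$ and $g$, and it has degree at most $4$ in $g$. We write it as $F(g,M)$.

Condition on $t$, and use the planted model of Lemma \ref{lem:hermite} for the vector $x$. Take $\xi_i=t_i$ in case (a), and $\xi_i=\pm t_i$ with independent uniform signs in case (b). Then $\E H_j(\xi_i)$ equals $H_j(t_i)$ if $p$ divides $j$ and vanishes otherwise. Since $\E_tH_j(t_i)^2=1$,
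\[
\E_t\Lambda^2\le\sum_{k=0}^D\binom{m+k-1}{k}\E|\ip{X,X'}|^k\le\sum_{k\ge0}\Big(\frac{m+D}{m_D}\Big)^k\le1.001 .
\]
Apply Theorem \ref{thm:cal} to the points $M(X)\in\mathcal K$ with $\eps=c_0\tau$, where $c_0$ is a small absolute constant. Denote the resulting points by $\hat M(g)$ and $\bar M$. If the constant in the definition of $D$ is large enough in terms of $c_0$, then $\|\delta\|_{L_2}\le\eps\Lambda$.

We average \eqref{eq:cal} over $t$. The first term on the right becomes $\E(\zeta^p-\zeta'^p)^2$, where $\zeta,\zeta'$ are standard Gaussian with correlation $e^{-\eps}$. This equals $2p(1-e^{-p\eps})\le8\eps$. As $\bar M$ is a convex combination of the $M(X)$, we have $\|F(\cdot,\bar M)\|_{L_2}\lesssim1+m^{-1}\sum_it_i^{2p}$. By the Cauchy--Schwarz inequality, the second term averages to at most $C\eps$. Hence
\[
\E_{t,g}\big[(\ell+\delta)F(g,\hat M)\big]\le C\eps .
\]
Furthermore, $\E_{t,g}(\ell-1)^2\le\E_t\Lambda^2-1$, so $\Pr[\ell<1/2]\le0.004$. Markov's inequality now gives
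\[
\Pr\big[F(g,\hat M)>\tau\big]\le0.004+2C\eps/\tau\le0.01
\]
for small $c_0$. Finally, $\hat M$ is an affine combination of the $M(X)$. Its first column is therefore $(1,\vect Z)$ with $\ip{Z,X_\star}=0$. Taking a Schur complement in $\hat M\succeq0$ gives $\hat M\succeq M(Z)$, and hence $\|y-\A(Z)\|_2^2\le F(\hat M)$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}\label{sec:proofsharp}

We plant $u$ in the top eigenspace of the objective, an idea of Bandeira, Kunisky and Wein \cite{bkw}. Replace $K$ by $K\cap\Delta_n$, which has size at most $r+n$. Fix $\theta\in(0,1/2)$ and put
\[
m=\lfloor(1-\theta)n\rfloor,\qquad\eps=\theta^3,\qquad D=\lceil C_\theta\log^{5/2}(rn)\rceil ,
\]
where $C_\theta$ is a large constant depending on $\theta$. Then $D=o(s^2/n)$, and in particular $D=o(n)$.

Use Lemma \ref{lem:hermite} with $u$ uniform in $\mathcal U_{s,n/s}$ and all $\xi_i=0$. Since $\sum_jH_j(0)^2z^j=(1-z^2)^{-1/2}$,
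\[
\Lambda^2=\sum_{k\le D/2}\binom{m/2+k-1}{k}\E\ip{u,u'}^{2k}.
\]
The description of the overlap in Section \ref{sec:proofmoment} gives $\E\cosh(\sigma s\ip{u,u'})\le\exp\big(\frac{s^2}{n}(\cosh\sigma-1)\big)$. For $1\le k\le D/2$ choose $\sigma^2=2kn/s^2=o(1)$. From $z^{2k}\le(2k)!\cosh z$ we obtain, uniformly in $k$,
\[
\E\ip{u,u'}^{2k}\le(2k)!\,(2kn)^{-k}e^{(1+o(1))k}.
\]
The binomial coefficient is at most $((m+D)/2)^k/k!$. Using $(2k)!\le4^kk!^2$ and $k!\le e\sqrt k\,(k/e)^k$, we see that the $k$-th term of $\Lambda^2$ is at most $e\sqrt k\,(1-\theta/2)^k$ for large $n$. Thus $\Lambda$ is bounded by a constant depending only on $\theta$. Theorem \ref{thm:cal} applies to the points $uu^\top$ with $\|\delta\|_{L_2}\le\eps$.

Let $F(g,Z)=m^{-1}\sum_ig_i^\top Zg_i$, which is non-negative on $K$. By \eqref{eq:cal},
\[
\E\big[(\ell+\delta)F(g,\hat Z)\big]\le(1-e^{-2\eps})+\sqrt3\,\eps\le4\eps .
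\]
Since $\E(\ell+\delta)\ge1$, the event $\mathcal E=\{F(g,\hat Z)\le8\eps\}$ satisfies
\[
\tfrac12\le\E[(\ell+\delta)\mathbf 1_{\mathcal E}]\le(\Lambda+1)\Pr[\mathcal E]^{1/2}.
\]
Let $P$ be the orthogonal projection onto the span of the $g_i$. The bound on the smallest singular value of a Gaussian matrix gives $\sum_ig_ig_i^\top\succeq(\theta^2n/16)P$ with probability $1-o(1)$. Hence, with probability at least some $c_\theta>0$,
\begin{equation}\label{eq:kernel}
\inf_{Z\in K}\tr(PZ)\le128\,\theta .
\end{equation}

Now let $G$ be the symmetric part of a standard Gaussian $n\times n$ matrix, with eigenvalues $\lambda_1\le\dots\le\lambda_n$, so that $w(K)=\E h_K(G)$. The projection onto its first $m$ eigenvectors has the same law as $P$. If it satisfies \eqref{eq:kernel}, then $K\subset\Delta_n$ implies
\[
h_K(G)\ge\lambda_{m+1}-128\,\theta\,(\lambda_{m+1}-\lambda_1).
\]
By the semicircle law and the bound $\|G\|_{2\to2}\lesssim\sqrt n$, the right-hand side is at least $(1-\kappa(\theta))\sqrt{2n}$ with probability $1-o(1)$, where $\kappa(\theta)\to0$ as $\theta\to0$. So $h_K(G)\ge(1-\kappa(\theta))\sqrt{2n}$ with probability at least $c_\theta/2$. As $\operatorname{Var}h_K(G)\le1$, Chebyshev's inequality gives $w(K)\ge(1-\kappa(\theta))\sqrt{2n}-\sqrt{2/c_\theta}$. Let $n\to\infty$ and then $\theta\to0$. \qed

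\section{Discussion and Open Questions}\label{sec:disc}

We showed that the gap found in \cite{oymak} is shared by all regularizers with a small semidefinite representation. For any other signal model, a lower bound against this class now requires only the moments of the overlap of two independent signals.

Three questions remain. First, we do not expect the exponent $5/2$ to be optimal. A version of Theorem \ref{thm:pos} with error $e^{-cd}$ for fixed $\eps$ would show that $m$ measurements require size $\exp(cs^2/m)$ in the sparse regime, up to polynomial factors in $n$.

Second, for growing $R$ and $Rs^2\gg n$, Corollary \ref{cor:matrix} does not match the upper bounds. By \eqref{eq:cov}, $m_D$ never exceeds $\sqrt{2N}$, so this range needs a different planted model in Theorem \ref{thm:cal}.

Finally, our relaxations see the data only through a misfit term. It is open whether the barrier holds for regularizers adapted to a given Gaussian operator $\A$, and for hierarchies that impose the noiseless measurement equations as exact polynomial constraints.

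\end{document}
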